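# Limit theory for the nonparametric maximum likelihood estimator under interval censoring without separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interval-censored data arise when an event can be detected only at inspections, and the nonparametric maximum likelihood estimator (NPMLE) is the standard estimator of the event time distribution from such data. However, its limit distribution has remained unknown when inspections can be arbitrarily close together. Groeneboom (1991) and Groeneboom and Wellner (1992) conjectured a Chernoff limit at the rate $(n\log n)^{1/3}$. In this article, we prove the conjecture, including its constant, under smoothness and positivity conditions on the event and inspection densities. It follows from a single limit theorem that allows a random number of inspections and covers separated, non-separated and intermediate designs. We also show that, in the non-separated case, the uniform error on compact interior intervals is $O_P(n^{-1/3})$, with no logarithmic factor. The proof writes the likelihood as a separable function of pairwise differences. It then uses maximum principles to show that the associated graph Laplacian acts on the estimation error, locally, as a multiple of the identity.

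## 1 Introduction

In many survival studies, the event of interest is not seen when it occurs. Infection, tumor onset and component failure are often detected only at a later visit. In this article, we consider the basic task with such data: estimating the distribution function $F_*$ of the event time $T\in(0,1]$.

A subject is inspected at times $0<S_1<\dots<S_K<1$. The number $K$ is finite and may be random, and the schedule is independent of $T$. With $S_0=0$ and $S_{K+1}=1$, we observe the interval $(L,R]=(S_j,S_{j+1}]$ that contains $T$. Given $n$ independent subjects, an NPMLE (Turnbull, 1976) is
$$
\hat F\in\operatorname*{arg\,max}_{F}\ \sum_{i=1}^n\log\{F(R_i)-F(L_i)\},\tag{1}
$$
where $F$ ranges over distribution functions on $(0,1]$.

When $K=1$, the solution of (1) is an isotonic regression and its behavior is well understood. When $K\ge2$, one term of (1) can involve two unknown values of $F$, and there is no explicit solution. Short intervals are the most troublesome, because they couple nearby values with very large weights. Existing limit theory excludes them by assuming a minimum gap between inspections.

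In this article, we remove that assumption. Our approach parallels the device that Suder and Molstad (2021) used to fit accelerated failure time models. They express a loss as a sum of scalar functions of pairwise differences and attach a dual variable to each pair. They then replace the resulting curvature matrix by a multiple of the identity, so that an update becomes one proximal step. For them, this replacement is a computational majorization. We show that for (1) such a replacement is asymptotically exact, so that the NPMLE behaves locally like one isotonic projection started from $F_*$.

We first state the conjecture and review earlier work. Section 3 gives the results and the steps of the argument. All proofs are in the Supplementary Material that follows the discussion.

### 1.1 Motivating example: two inspections

Let $K=2$, let $(S_1,S_2)$ have density $h$, and let $f_*=F_*'$. Suppose that $h(t,t)>0$, as happens when the inspections are two ordered uniform variables. Write
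$$\mathcal C=\operatorname*{arg\,min}_{x\in\mathbb R}\{W(x)+x^2\},$$
where $W$ is a two-sided standard Brownian motion. The law of $\mathcal C$ is Chernoff's distribution. The conjecture of Groeneboom (1991) and Groeneboom and Wellner (1992, Part II, Section 5.2) is
$$
(n\log n)^{1/3}\{\hat F(t)-F_*(t)\}\ \xrightarrow{d}\ \left\{\frac{6f_*(t)^2}{h(t,t)}\right\}^{1/3}\mathcal C.\tag{2}
$$
This rate is faster than the usual $n^{1/3}$, and the constant depends on the inspection law only through its density on the diagonal.

## 2 Existing approaches

The main evidence for (2) comes from the iterative convex minorant algorithm, which retains only the diagonal of the Hessian of (1). Groeneboom and Wellner (1992) proved (2) for one step of this algorithm started at the unknown $F_*$. Their "working hypothesis" was that the NPMLE behaves in the same way.

Groeneboom (1996) controlled the off-diagonal terms when $K=2$ and $S_2-S_1$ is bounded away from zero. He obtained a Chernoff limit at rate $n^{1/3}$, and this is the closest earlier theorem to ours. Without separation, the off-diagonal kernel is not integrable, and that argument does not apply.

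Other results concern different quantities. Geskus and Groeneboom (1999) proved efficiency of smooth functionals of the NPMLE without separation. For random $K$, Schick and Yu (2000) proved consistency and Song (2004) obtained global rates. Birgé (1999) showed that $(n\log n)^{1/3}$ is the optimal pointwise rate and attained it with a histogram-type estimator; see also Groeneboom and Ketelaars (2011). More recently, Groeneboom (2025) described the non-separated problem as open and raised doubts about (2). We know of no earlier proof of (2), or of its rate, for the NPMLE.

We borrow three standard devices from this literature: examining an integral equation where its solution is extreme, testing the optimality conditions with functions of $\hat F$, and passing from $\hat F$ to its inverse.

## 3 Limit theory through pairwise differences

### 3.1 Overview of the results

The schedule enters only through the measure
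$$Q(A)=\mathrm E\sum_{j=0}^K\mathbf 1\{(S_j,S_{j+1})\in A\},$$
because $(L,R)$ has law $P(du,dv)=\{F_*(v)-F_*(u)\}\,Q(du,dv)$. We assume the following for some Hölder exponent $\gamma\in(0,1]$.

**(C1)** $F_*$ has a positive Hölder continuous density $f_*$ on $[0,1]$.

**(C2)** Apart from a possible atom at $(0,1)$, the measure $Q$ has density $q(u,v)$ on $\{0<u<v<1\}$, density $q_0(v)$ on $\{u=0\}$, and density $q_1(u)$ on $\{v=1\}$. The functions $q_0,q_1$ are Hölder continuous, with $q_0+q_1>0$ on $[0,1]$. The triangle $\{u\le v\}$ can be divided into finitely many strips $\{c_j\le v-u<c_{j+1}\}$, on each of which $q$ is Hölder continuous.

When $K=2$, $q=h$ and $q_0,q_1$ are the marginal densities of $S_1,S_2$. The strips allow a minimum gap between visits. Inspections from a Poisson process of rate $\mu$ satisfy (C2) with $q(u,v)=\mu^2e^{-\mu(v-u)}$.

Extend $q$ symmetrically, and define
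$$
\kappa(t)=\frac{q_0(t)}{F_*(t)}+\frac{q_1(t)}{1-F_*(t)},\qquad
I_n(t)=\kappa(t)+\int_{|v-t|\ge n^{-1/3}}\frac{q(t,v)}{|F_*(v)-F_*(t)|}\,dv,
$$
where the integral is over $v\in(0,1)$. The following results hold for any choice of maximizer in (1).

**Theorem 1.** *Assume (C1) and (C2). For distinct $t_1,\dots,t_k\in(0,1)$, the variables*
$$
\left\{\frac{nI_n(t_j)}{4f_*(t_j)}\right\}^{1/3}\{\hat F(t_j)-F_*(t_j)\},\qquad j=1,\dots,k,
$$
*converge jointly in distribution to independent copies of $\mathcal C$.*

If $q(t,t)>0$, then $I_n(t)\sim 2q(t,t)\log n/\{3f_*(t)\}$. Hence **(2) holds**, and it extends to a random number of inspections with $q$ in place of $h$. If $q(t,t)=0$, then $I_n(t)$ has a finite limit and the rate is $n^{1/3}$, whether or not inspections are separated. For $K=1$ with inspection density $g$, we recover the classical value $I_n=g/\{F_*(1-F_*)\}$.

**Theorem 2.** *Assume (C1) and (C2). Then $\sup_{[0,1]}|\hat F-F_*|=O_P(n^{-1/3}\log n)$. Moreover, for each $\varepsilon\in(0,1/2)$,*
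$$
\sup_{\varepsilon\le t\le1-\varepsilon}I_n(t)^{1/3}|\hat F(t)-F_*(t)|=O_P\{(\log n/n)^{1/3}\}.
$$
*In particular, the uniform error is $O_P(n^{-1/3})$ on every compact subinterval of $(0,1)$ on which $q(t,t)>0$.*

### 3.2 Formulation and optimality conditions

The points $0,1,L_i,R_i$ divide $(0,1]$ into half-open gaps. Moving the mass of a maximizer to the midpoints of these gaps does not change the likelihood. We work with such a version, and return to general versions at the end of the proofs. Reflection $t\mapsto1-t$ preserves this form and our assumptions, so each upper bound on $\hat F-F_*$ gives a corresponding lower bound.

For a function $g$, let $\nabla_i g=g(R_i)-g(L_i)$. Thus $\nabla$ is the incidence matrix of a graph with one edge per subject. Put
$$\phi=\hat F-F_*,\qquad p_i=\nabla_iF_*,\qquad \hat p_i=\nabla_i\hat F>0.$$
The dual variable for the $i$th pair is $1/\hat p_i$. Differentiating (1) toward a point mass gives
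$$
D(t):=\sum_i\frac{\nabla_i\mathbf 1_{[t,\infty)}}{\hat p_i}\le n\quad(0<t\le 1),\qquad\text{with equality at every atom of }\hat F.\tag{3}
$$
The equality holds because $\int D\,d\hat F=n$.

Call an observation *inner* if $0<L_i<R_i<1$, and *outer* otherwise. Its *length* is $R_i-L_i$. The next lemma provides a test function for which no observation, however short, has a large positive contribution. Let $c_0=\frac12\min f_*$, and set $\hat F=0$ to the left of zero.

**Lemma 1.** *Let $\omega>0$ and $s\in(0,1-\omega)$ satisfy $\hat F(s)-\hat F(s-\omega)\ge c_0\omega$. Define*
$$
\psi(t)=\mathbf 1(t<s+\omega)\min\left[1,\frac{\{\hat F(t)-\hat F(s)+c_0\omega\}_+}{c_0\omega}\right].
$$
*There are constants $A,C$, depending only on $f_*$, for which the following hold.*

1. *The function $\psi$ is an average of indicators of subintervals of $(s-\omega,s+\omega)\cap(0,1)$. It equals one on $[s,s+\omega)$, and $\phi\ge\phi(s)-C\omega$ wherever $\psi>0$.*
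2. *We have $\sum_i\nabla_i\psi/\hat p_i\ge0$, and every term is at most $1/(c_0\omega)$.*
3. *If an inner observation has length at least $A\omega$, and $\phi\le\phi(s)+2\omega$ at both its endpoints, then*
$$\frac{\nabla_i\psi}{\hat p_i}\le\frac{\nabla_i\psi}{p_i}+\frac{C\omega|\nabla_i\psi|}{p_i^2}.$$

From now on, write
$$
\lambda=\log n,\quad w=n^{-1/3},\quad \rho_1=\lambda^7w,\quad r=\lambda^{16}w,\quad\rho=\lambda^{19}w,\quad d(t)=\min(t,1-t).
$$
Applying Lemma 1 at the maximum of $\phi$ gives a first bound.

**Proposition 1.** *There is a constant $C_0$ such that, with probability tending to one, $\|\phi\|_\infty\le m:=C_0\lambda w$.*

### 3.3 Replacing the Laplacian by a multiple of the identity

Call an observation *$\ell$-short* if it is inner and has length less than $\ell$, and *$\ell$-long* otherwise. For an interval $J\subset(0,1)$, define
$$
\hat Z_\ell(J)=\sum_{\ell\text{-long}}\frac{\nabla_i\mathbf 1_J}{\hat p_i},\qquad Z_\ell(J)=\sum_{\ell\text{-long}}\frac{\nabla_i\mathbf 1_J}{p_i}.
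$$
The population curvature of the long observations is the Laplacian
$$
\mathcal L_\ell g(t)=\kappa(t)g(t)+\int k_\ell(t,v)\{g(t)-g(v)\}\,dv,\qquad
k_\ell(t,v)=\frac{q(t,v)\mathbf 1(|v-t|\ge\ell)}{|F_*(v)-F_*(t)|},
$$
where $k_\ell(t,v)=0$ for $v\notin(0,1)$.

**Proposition 2.** *With probability tending to one, for $\ell\in\{\rho_1,\rho\}$ and all intervals $J$ with $d(J):=\inf_Jd\ge\rho/2$,*
$$
\hat Z_\ell(J)=Z_\ell(J)-n\int_J\mathcal L_\ell\phi+O\left\{\frac{n(|J|+w)w}{\lambda^2d(J)}\right\}.
$$

A second maximum principle shows that local averages of $\phi$ are much smaller than $w$. This removes the off-diagonal part of the Laplacian. Fix $\varepsilon\in(0,1/2)$, and for $t_0\in[\varepsilon,1-\varepsilon]$ put
$$a=\kappa(t_0)+\int k_\rho(t_0,v)\,dv,\qquad\delta=(na)^{-1/3}.$$

**Proposition 3.** *With probability tending to one, for all such $t_0$ and all intervals $J\subset[t_0-n^{-1/4},t_0+n^{-1/4}]$,*
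$$
\hat Z_\rho(J)=Z_\rho(J)-na\int_J\phi+O\{n(|J|+w)w/\lambda\}.
$$

We can now apply Lemma 1 again, with the full local curvature $na$ available.

**Proposition 4.** *There are a constant $C$ and events $\mathcal E_n$ with $\Pr(\mathcal E_n)\to1$ such that, for all $t_0\in[\varepsilon,1-\varepsilon]$ and $y\in[\lambda^{3/10},\lambda]$,*
$$
\Pr\Big(\mathcal E_n\cap\Big\{\sup_{|t-t_0|\le2\rho}|\phi(t)|>C\delta y^{1/3}\Big\}\Big)\le C\lambda^{22}e^{-y}.
$$

The choice $y=\lambda$ gives Theorem 2. The choice $y=\lambda^{3/10}$ makes the short observations near $t_0$ negligible, which leads to Theorem 1.

## 4 Discussion

We have obtained the limit distribution of the NPMLE without separating the inspections. The estimator adapts to the additional information in nearby inspections without a tuning parameter.

Our conditions are imposed on all of $[0,1]$, as is usual in the theory of smooth functionals for this model. We have not proved (2) under assumptions at the point $t$ alone, and we do not prove a lower bound matching Theorem 2. Several errors in the proof decay only as powers of $1/\log n$, so (2) need not be accurate at moderate sample sizes.

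A natural next problem is to allow $q$ to be unbounded on the diagonal. Very short intervals may then supply most of the information, and we do not expect the Laplacian to reduce to a multiple of the identity.

## Supplementary Material

Throughout, $n$ is large. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $F_*$, $Q$ and, in the local arguments, $\varepsilon$. We extend $\phi$ by zero outside $[0,1]$.

### S.1 Preliminary bounds

Every inspection ends one interval and starts another. Therefore
$$
q_0(t)+\int_0^tq(u,t)\,du=q_1(t)+\int_t^1q(t,v)\,dv.\tag{4}
$$
It follows that $q_0(0)\ge q_1(0)$ and $q_1(1)\ge q_0(1)$. Thus $q_0(0)$ and $q_1(1)$ are positive, and $\kappa\asymp1/d$.

For small $\ell$ and $d(J)\ge\ell$, (4) and Hölder continuity give
$$
\mathrm EZ_\ell(J)=n\int_J\int_0^\ell\{q(t,t+l)-q(t-l,t)\}\,dl\,dt=O(n|J|\ell^{1+\gamma}).\tag{5}
$$
The same bound holds for the mean of $\sum\nabla_i\mathbf 1_J/p_i$ over inner observations whose lengths lie in any subinterval of $(0,\ell)$.

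Before truncation, the kernel $k_\ell(t,v)$ is $|v-t|^{-1}$ times a bounded function that is Hölder continuous on each strip. Hence, for $\ell\ge w$ and $|x|\le d(t)/2$, we have $\int k_\ell(t,v)\,dv\lesssim\lambda$ and
$$
\int|k_\ell(t+x,t+x+z)-k_\ell(t,t+z)|\,dz+|\kappa(t+x)-\kappa(t)|\lesssim\frac{\lambda|x|^\gamma}{d(t)}+\frac{|x|}{d(t)^2}.\tag{6}
$$
If also $|x|\le\ell/2$, then
$$
\int|k_\ell(t,v+x)-k_\ell(t,v)|\,dv\lesssim\lambda|x|^\gamma+|x|/\ell+|x|/d(t).\tag{7}
$$
The terms linear in $|x|$ account for the singular denominators, the truncation and the edges of the strips and of $(0,1)$.

Inner observations with an endpoint in $dt$ and length in $dl$ have expected count $O(nl\,dl\,dt)$. Sums over observations will be controlled by the following standard bound.

**Lemma 2.** *Let $|b|\le B$ and $nP(b^2)\le\sigma^2$. For $y\ge1$, with probability at least $1-e^{-y}$,*
$$
\sup_E\Big|\sum_i(b\mathbf 1_E)(L_i,R_i)-nP(b\mathbf 1_E)\Big|\lesssim\sigma\sqrt y+By,
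$$
*where $E$ ranges over products of intervals. If $b\ge0$, then on the same event $\sum_i b(L_i,R_i)\lesssim nP(b)+By$, provided we take $\sigma^2=BnP(b)$.*

*Proof.* Rectangles form a VC class, so the expected supremum is $O(\sigma)$ by Theorem 2.14.1 of van der Vaart and Wellner (1996). Bousquet's (2002) inequality gives the tail bound. The last assertion follows from $\sigma\sqrt y\le nP(b)+By$. ∎

We apply Lemma 2 with $b$ restricted to observations having an endpoint in a fixed window. Every interval of length at most $4\omega$ lies in one of $O(1/\omega)$ fixed windows of length $8\omega$. A union bound therefore covers random intervals and averages of their indicators. In Sections S.3–S.5 we take $y=\lambda$ and apply the lemma $O(n^{2/3})$ times, so all these bounds hold together with probability tending to one.

### S.2 Proof of Lemma 1

Write $\psi=G-\mathbf 1_{[s+\omega,\infty)}$, where $G$ is the minimum in the definition of $\psi$. Then $G$ is a distribution function whose atoms are atoms of $\hat F$. It vanishes on $(-\infty,\max(0,s-\omega)]$ and equals one on $[s,\infty)$. Where $\psi>0$, we have $\hat F>\hat F(s)-c_0\omega$ and $F_*\le F_*(s)+\omega\max f_*$. This proves part 1.

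By (3), $\sum_i\nabla_i\psi/\hat p_i=n-D(s+\omega)\ge0$. Also, $\nabla_i\psi\le\nabla_iG\le\hat p_i/(c_0\omega)$. This proves part 2.

For part 3, take $A\ge2$, so that $\psi$ is positive at no more than one endpoint. If $\psi(R_i)>0$, part 1 gives $\hat p_i\ge p_i-C'\omega$. If $\psi(L_i)>0$, it gives $\hat p_i\le p_i+C'\omega$. Choose $A$ so large that $p_i\ge2C'\omega$, and take reciprocals. ∎

### S.3 Proof of Proposition 1

Constants in this proof do not depend on $C_0$. By reflection, it suffices to bound $\phi$ from above. The function $\phi$ is upper semicontinuous, so it attains its maximum at some $s$. Suppose that $\phi(s)>m$.

Then $\hat F(s)>m$ and $1-F_*(s)>m$. If $s\ge w$, maximality gives
$$\hat F(s)-\hat F(s-w)\ge F_*(s)-F_*(s-w)\ge c_0w.$$
If $s<w$, the left side is $\hat F(s)>m$. Thus Lemma 1 applies with $\omega=w$, and $\phi\ge m/2$ wherever $\psi>0$. We bound the two kinds of terms in $\sum_i\nabla_i\psi/\hat p_i$.

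*Inner observations.* By Lemma 2, only $O(nw^3+\lambda)=O(\lambda)$ observations of length less than $Aw$ have an endpoint within $w$ of $s$. They contribute at most $O(\lambda/w)$.

To the remaining inner observations we apply part 3 of Lemma 1. Lemma 2 gives
$$\sum|\nabla_i\psi|/p_i^2\lesssim nw\lambda+\lambda/w^2\lesssim\lambda/w^2.$$
With $\sigma^2\lesssim nw\lambda$ and $B\lesssim1/w$, it also shows that $\sum\nabla_i\psi/p_i$ is within $O(\lambda/w)$ of its population value. By (4), that value is $n\int\psi(q_1-q_0)+O(nw^2)$. The inner observations therefore contribute at most
$$
n\int\psi(q_1-q_0)+O(\lambda/w).\tag{8}
$$

*Outer observations.* If $L_i=0$, the term is at most $\psi(R_i)/(p_i+m/2)$. If $R_i=1$ and $\psi(L_i)>0$, then $0<\hat p_i\le p_i-m/2$, so the term is at most
$$-\psi(L_i)\{1/p_i+m/(2p_i^2)\}.$$
The population value of the sum of these upper bounds is
$$
n\int\psi(q_0-q_1)-\frac{nm}{2}\int\psi\left\{\frac{q_0}{F_*+m/2}+\frac{q_1}{1-F_*}\right\}.\tag{9}
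$$
Put $M=1/\{d(s)+m\}\gtrsim1$. On $[s,s+w)$, the expression in braces is at least a constant times $M$. The second term in (9) is thus at most $-cnmwM=-cC_0\lambda M/w$ for some $c>0$.

The weights on $\psi$ in these upper bounds are $O\{1/(p_i+m)\}$. Lemma 2, with $\sigma^2\lesssim nwM$ and $B\lesssim M$, bounds the deviation from (9) by $O(\lambda M/w)$.

Adding (8) and (9), we obtain $0\le(C-cC_0)\lambda M/w$. This is impossible when $C_0$ is large. ∎

### S.4 Proof of Proposition 2

Work on the event of Proposition 1. Every $\ell$-long observation with an endpoint in $J$ has $p_i\gg m$. Hence
$$
\frac1{\hat p_i}=\frac1{p_i}-\frac{\nabla_i\phi}{p_i^2}+O\left(\frac{m^2}{p_i^3}\right).\tag{10}
$$
The population value of $\sum\nabla_i\mathbf 1_J\nabla_i\phi/p_i^2$ over the long observations is $n\int_J\mathcal L_\ell\phi$. We must bound the deviation from this value and the sum of the remainders.

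Partition $[0,1]$ into cells of length comparable to $w$. By additivity, we may assume that $J$ lies in one cell. On any cell, both the supremum and the total variation of $\phi$ are $O(m)$, because $\hat F$ is monotone. On a pair of cells, $\nabla\mathbf 1_J\nabla\phi$ is consequently an integral of rectangle indicators against a signed measure of total mass $O(m)$.

Consider inner observations whose other endpoint is $j\gtrsim\ell/w\ge\lambda^7$ cells away. They have $p_i\asymp jw$. Their expected number is $O(j)$, and by Lemma 2 so is their actual number. Their remainders in (10) sum to $O\{m^2/(j^2w^3)\}$. Lemma 2, with weight $1/p_i^2$, bounds their deviation by $O\{m\sqrt{\lambda j}/(jw)^2\}$. Summing over $j$ gives
$$
O\left[nw\left\{\frac{m^2}{\ell}+m\sqrt{\frac{\lambda w}{\ell}}\right\}\right]=O(nw^2/\lambda^2).
$$

For each of the two kinds of outer observation, the $p_i$ are comparable to a common value $p\gtrsim d(J)\gtrsim\rho$. There are $O(nwp)$ such observations. Their remainders and deviation total
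$$O\{nwm^2/p^2+m\sqrt{\lambda nwp}/p^2\}=O\big[nw^2/\{\lambda^2d(J)\}\big].\qquad∎$$

### S.5 Proof of Proposition 3

For a point $t$, let $\chi_t(u)=(1-|u-t|/r)_+$ and $\phi_r(t)=r^{-1}\int\chi_t\phi$. We first show that
$$
\sup_{d(t)\ge\rho}|\phi_r(t)|\lesssim w/\lambda^2.\tag{11}
$$

*An equation for the local averages.* Fix $t$ with $d=d(t)\ge\rho$, and put $\bar\chi=\chi_t\circ F_*^{-1}\circ\hat F$. This function is an average of indicators of subintervals of $[t-2r,t+2r]$. It satisfies
$$|\bar\chi-\chi_t|\lesssim m/r,\qquad|\nabla_i\bar\chi|\lesssim\hat p_i/r.$$
It jumps only at atoms of $\hat F$ and vanishes at $0$ and $1$. Thus (3) gives $\sum_i\nabla_i\bar\chi/\hat p_i=0$.

By Lemma 2, there are $O(nr\rho_1^2)$ observations that are $\rho_1$-short and have an endpoint in $[t-2r,t+2r]$. Their total contribution is $O(n\rho_1^2)=O(nrw/\lambda^2)$. For subintervals $J$ of this window, (5) and Lemma 2 give
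$$
|Z_{\rho_1}(J)|\lesssim nr\rho_1^{1+\gamma}+\lambda\sqrt{nr/d}+\lambda/\rho_1\lesssim nrw/(\lambda^2d).
$$
Proposition 2 now implies that $|r^{-1}\int\bar\chi\,\mathcal L_{\rho_1}\phi|\lesssim w/(\lambda^2d)$. On this window $|\mathcal L_{\rho_1}\phi|\lesssim m\lambda/d$, so the same bound holds with $\chi_t$ in place of $\bar\chi$.

Write the integral in $\mathcal L_{\rho_1}$ in the variable $z=v-t$. By (6), interchanging $\mathcal L_{\rho_1}$ and the local average costs at most
$$O\{m(\lambda r^\gamma/d+r/d^2)\}=O\{w/(\lambda^2d)\}.$$
We conclude that
$$
|\mathcal L_{\rho_1}\phi_r(t)|\lesssim w/\{\lambda^2d(t)\}\qquad\text{whenever }d(t)\ge\rho.\tag{12}
$$

*The maximum principle.* Let $t$ maximize $\phi_r$ over $\{d\ge\rho\}$. Only points $v$ with $d(v)<\rho$ can contribute negatively to the integral in $\mathcal L_{\rho_1}\phi_r(t)$. Moreover,
$$\int_{d(v)<\rho}k_{\rho_1}(t,v)\,dv\lesssim\lambda\rho/d(t),$$
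as is seen by considering $d(t)\le2\rho$ and $d(t)>2\rho$ separately. Hence
$$\kappa(t)\phi_r(t)\le\mathcal L_{\rho_1}\phi_r(t)+Cm\lambda\rho/d(t).$$
Since $\kappa\asymp1/d$, (12) gives $\phi_r(t)\lesssim w/\lambda^2$. The minimum is treated in the same way, which proves (11).

*The off-diagonal term.* For $d(t)\ge\varepsilon/2$, (7) and (11) give
$$
\Big|\int k_\rho(t,v)\phi(v)\,dv\Big|\le\Big|\int k_\rho(t,v)\phi_r(v)\,dv\Big|+Cm(\lambda r^\gamma+r/\rho)\lesssim w/\lambda.
$$
Here the region $d(v)<\rho$ contributes only $O(m\rho)$. If $|t-t_0|\le n^{-1/4}$, then (6) also gives
$$\kappa(t)+\int k_\rho(t,v)\,dv=a+O(\lambda n^{-\gamma/4}).\tag{13}$$
Thus $\mathcal L_\rho\phi(t)=a\phi(t)+O(w/\lambda)$. Substitution into Proposition 2 completes the proof. ∎

### S.6 Proofs of Proposition 4 and Theorem 2

Hölder continuity gives
$$a=2q(t_0,t_0)f_*(t_0)^{-1}\log(1/\rho)+O(1),\qquad 1\lesssim a\lesssim\lambda.$$
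It follows that $q(u,v)\lesssim a/\lambda$ when $u$ and $v$ are within $2n^{-1/4}$ of $t_0$. We draw two consequences. First, $I_n(t_0)/a=1+O(\log\lambda/\lambda)$, uniformly in $t_0$. Second, near $t_0$, the expected number of $\rho$-short observations with an endpoint in $dt$ and length in $dl$ is
$$
O\{l\,dl\,dt/(\lambda\delta^3)\}.\tag{14}
$$

Let $\mathcal E_n$ be the event on which Propositions 1 and 3 hold for the data and their reflection. Put $\omega=\delta y^{1/3}$, and let $s$ maximize
$$\phi(t)-(\delta/\rho)|t-t_0|,\qquad t\in[0,1].$$
On $\mathcal E_n$, we have $|s-t_0|\le2m\rho/\delta\le\lambda^{21}w$. Only $O(\lambda^{22})$ fixed windows are therefore needed. We apply Lemma 2 on them with parameter $y$, at a total failure probability of $O(\lambda^{22}e^{-y})$.

Maximality gives $\phi(v)\le\phi(s)+(\delta/\rho)|v-s|$ for all $v$. Since $\delta/\rho\to0$, Lemma 1 applies at $s$. Its third part applies to every $\rho$-short observation of length at least $A\omega$ with $\nabla_i\psi\ne0$. We bound four contributions, using (5), (14) and Lemma 2.

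1. There are $O(y)$ relevant inner observations of length less than $A\omega$. They contribute at most $O(y/\omega)$.
2. Over inner observations with length in $[A\omega,\rho)$, the sum $\sum\nabla_i\psi/p_i$ has population value $o(1/\delta)$. Lemma 2 applies with $\sigma^2\lesssim\omega\log\lambda/(\lambda\delta^3)$ and $B\lesssim1/\omega$.
3. Over the same observations, $\omega\sum|\nabla_i\psi|/p_i^2\lesssim\omega^2\log\lambda/(\lambda\delta^3)+y/\omega$.
4. By Proposition 3, the $\rho$-long observations contribute $-na\int\psi\phi+O(1/\delta)$ plus an average of values $Z_\rho(J)$. These values have mean $o(1/\delta)$, and Lemma 2 applies with $\sigma^2\lesssim na\omega$ and $B\lesssim1/\rho$.

Apart from $-na\int\psi\phi$, each contribution is at most $O(y^{2/3}/\delta)=O(na\omega^2)$. Part 2 of Lemma 1 therefore gives $\int\psi\phi\lesssim\omega^2$. By part 1, either $\phi(s)\le C\omega$ or $\int\psi\phi\ge\omega\{\phi(s)-C\omega\}$. In both cases, $\phi(s)\le C'\omega$.

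For $|t-t_0|\le2\rho$, it follows that $\phi(t)\le C'\omega+2\delta$. Reflection gives the lower bound and proves Proposition 4.

For Theorem 2, the first assertion is Proposition 1. For the second, take $y=\lambda$ and a grid of points $t_0$ with spacing $\rho$. The union bound is $O(n^{1/3}\lambda^{22}/n)\to0$. Finally, $I_n(t)\asymp a$ for $|t-t_0|\le2\rho$, by (13). ∎

### S.7 Proof of Theorem 1

Fix $t_0$, and put $f=f_*(t_0)$ and $\xi=\lambda^{1/10}$. Proposition 4 with $y=\xi^3$ shows that, with probability tending to one,
$$
\sup_{|t-t_0|\le2\rho}|\phi(t)|\lesssim\delta\xi.\tag{15}
$$
We work on the window $V=[t_0-\delta\xi^2,t_0+\delta\xi^2]$.

*Short observations are negligible.* By (14), the expected number of inner observations with an endpoint in $V$ and length less than $\delta\xi^3$ is $O(\xi^8/\lambda)\to0$. We may assume that there are none.

For the other $\rho$-short observations with an endpoint in $V$, (15) gives $|1/\hat p_i-1/p_i|\lesssim\delta\xi/p_i^2$. By (14), the sum of these bounds has expectation
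$$O\{\xi^3\log\lambda/(\lambda\delta)\}=o(1/\delta).$$
Their sum $\sum\nabla_i\mathbf 1_J/p_i$ is also $o_P(1/\delta)$, uniformly over $J\subset V$. This follows from (5) and Lemma 2, with $\sigma^2\lesssim\xi^2\log\lambda/(\lambda\delta^2)$ and $B\lesssim1/(\delta\xi^3)$.

*The local expansion.* Define
$$
W_n(x)=\begin{cases}\delta Z_\rho([t_0,t_0+\delta x)),&x\ge0,\\-\delta Z_\rho([t_0+\delta x,t_0)),&x<0,\end{cases}
\qquad
H_n(x)=\delta^{-2}\int_{t_0}^{t_0+\delta x}\{\hat F(u)-F_*(t_0)\}\,du.
$$
The function $H_n$ is convex. For $s<t$, we have $D(s)-D(t)=\sum_i\nabla_i\mathbf 1_{[s,t)}/\hat p_i$. Combining Proposition 3, the preceding step, (C1) and $na\delta^3=1$ gives
$$
\delta\{D(t_0)-D(t_0+\delta x)\}=W_n(x)+\tfrac12fx^2-H_n(x)+o_P(1),\tag{16}
$$
uniformly for $|x|\le\xi^2$.

The process $W_n$ is a sum of independent terms of size $O(\delta/\rho)=o(1)$, and its mean is uniformly $o(1)$ by (5). No $\rho$-long observation has both endpoints in $V$. By (13), for $J\subset V$, the summed second moments of the terms in $\delta Z_\rho(J)$ equal
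$$\delta^2na|J|\{1+o(1)\}=(|J|/\delta)\{1+o(1)\}.$$
The covariance of $W_n$ therefore converges to that of $W$. The central limit theorem for VC classes changing with $n$ (van der Vaart and Wellner, 1996, Theorem 2.11.22) gives $W_n\Rightarrow W$ uniformly on compact sets. Lemma 2 also gives
$$
\mathrm E\sup_{|x|\le M}|W_n(x)|\lesssim\sqrt M,\qquad1\le M\le\xi^2.\tag{17}
$$

*Inversion.* For fixed $z\in\mathbb R$, let
$$x_z=\inf\{x:\hat F(t_0+\delta x)\ge F_*(t_0)+\delta z\}.$$
By (15), $|x_z|\lesssim\xi$ with probability tending to one. The point $t_0+\delta x_z$ is an atom of $\hat F$, so by (3), $x_z$ minimizes the left side of (16). It also minimizes $H_n(x)-zx$. Adding these two facts shows that $x_z$ minimizes
$$W_n(x)+\tfrac12fx^2-zx$$
over $|x|\le\xi^2$, up to an $o_P(1)$ error.

Compare the value at $x_z$ with the value zero at $x=0$. Markov's inequality and (17) on dyadic shells give $\limsup_n\Pr(|x_z|>M)\lesssim M^{-3/2}$ for all large $M$. Thus $x_z$ is tight.

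The limit $W(x)+fx^2/2-zx$ is continuous, tends to infinity, and has an almost surely unique minimizer. The argmax continuous mapping theorem (van der Vaart and Wellner, 1996, Theorem 3.2.2) and Brownian scaling yield
$$x_z\xrightarrow{d}z/f+(2/f)^{2/3}\mathcal C.$$
The law of $\mathcal C$ is continuous and symmetric. Consequently,
$$
\Pr\{\phi(t_0)\ge\delta z\}=\Pr(x_z\le0)\longrightarrow\Pr\{(4f)^{1/3}\mathcal C\ge z\}.
$$
Since $I_n(t_0)/a\to1$, this proves the theorem at one point.

For two distinct points, an observation has an endpoint in each of two windows of length $O(w)$ with probability $O(w^2)$, and then $p_i\gtrsim1$. The covariances between the two local processes are thus $O(nw^4)\to0$. Their Brownian limits are independent, and the inversion argument applies jointly at $t_1,\dots,t_k$.

*Other maximizers.* The intensity of the observed endpoints at $t$ is at least $n\{q_0F_*+q_1(1-F_*)\}(t)\gtrsim nd(t)$. The largest gap between endpoints is therefore $\Delta=O_P\{(\lambda/n)^{1/2}\}=o_P(\delta)$. Any maximizer $\tilde F$ and its midpoint version $\hat F$ satisfy
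$$\hat F(t-\Delta)\le\tilde F(t)\le\hat F(t+\Delta).$$
This preserves the bounds in Theorem 2. In the inversion argument, it replaces $\{x_z\le0\}$ by $\{x_z\le o_P(1)\}$, which has the same limiting probability. Both theorems therefore hold for $\tilde F$. ∎
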